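\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Overtaking collisions in FPUT chains]{Inelasticity of overtaking collisions in Fermi--Pasta--Ulam--Tsingou chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
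We study small solitary waves moving in the same direction in the chain
$$\ddot r_n=V'(r_{n+1})-2V'(r_n)+V'(r_{n-1}).$$
Suppose either that $V'''(0)\neq0$ and the Taylor series of $V$ is not that of a Toda potential, or that $V'''(0)=0<V''''(0)$. We prove that a solution asymptotic to a sum of two or more such waves, of the same sign, at one end of time is never asymptotic to a sum of such waves at the other end. The smallness threshold depends only on $V$. The number of waves and the ratios of their amplitudes are arbitrary.

The result covers the classical $\alpha$ and $\beta$ chains, and it characterizes the Toda lattice among analytic potentials with $V'''(0)\ne0$. The proof adapts the comparison of spatial tails introduced by Martel and Merle for the quartic gKdV equation. Here the relevant tail is carried by a linear wave moving against the solitons.
\end{abstract}

\maketitle

\section{Introduction}

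\subsection{Setting of the problem}
We consider the Fermi--Pasta--Ulam--Tsingou (FPUT) chain \cite{FPU} for $u=(r,p)$,
\begin{equation}\label{fpu}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=f(r_n)-f(r_{n-1}),\qquad n\in\mathbb Z,
\end{equation}
where $f=V'$, $V\in C^\infty(\R)$, $V(0)=V'(0)=0$ and $V''(0)>0$. Solutions take values in $\ell^2$, whose norm is written $\|\cdot\|$. They conserve the energy
$$H(u)=\sum_n \big(\tfrac12p_n^2+V(r_n)\big).$$
We write \eqref{fpu} as $\dot u=JH'(u)$, with $J$ the corresponding skew-symmetric difference operator. It implies $\ddot r=\Delta f(r)$, where $\Delta g(x)=g(x+1)-2g(x)+g(x-1)$, and it is invariant under
\begin{equation}\label{sym}
(r_n,p_n)(t)\mapsto (r_{-n},p_{1-n})(-t).
\end{equation}

After rescaling $t$ and $u$, we assume one of the following:
\begin{itemize}
\item[(A)] $f(r)=e^r-1+br^k+O(r^{k+1})$ for some integer $k\ge3$ and some $b\neq0$;
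\item[(B)] $f(r)=r+\frac23r^3+O(r^4)$.
\end{itemize}
Case (A) means that $V'''(0)\ne0$ and that $V$ does not have the Taylor series of a Toda potential. It contains the $\alpha$ chain $f=r+\alpha r^2$. Case (B) means that $V'''(0)=0<V''''(0)$. It contains the $\beta$ chain $f=r+\beta r^3$, $\beta>0$.

For $c>1$, define $\ka>0$ by $c=\sinh\ka/\ka$. For $c$ close to the sound speed $1$, there are solutions $U_c(n-ct-\rho)$, $\rho\in\R$, called \emph{solitons}, with $U_c=(\phi_c,\pi_c)$ and
\begin{equation}\label{prof}
c^2\phi_c''=\Delta f(\phi_c),\qquad \pi_c(x)=-\frac1c\int_{x-1}^xf(\phi_c).
\end{equation}
The profile $\phi_c$ is even. It is close to $\ka^2\sech^2\ka x$ in case (A) and to $\ka\sech2\ka x$ in case (B); see Lemma~\ref{le:prof}. A solution is an \emph{outgoing multi-soliton} if
\begin{equation}\label{multi}
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^NU_{c_j}(\cdot-c_jt-\rho_j)\Big\|=0
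\end{equation}
for some $N\geq1$, $1<c_N<\dots<c_1$ and $\rho_j\in\R$. It is an \emph{ingoing multi-soliton} if \eqref{multi} holds as $t\to-\infty$. A global solution with both properties is a \emph{pure multi-soliton}. Its numbers of solitons $N^\pm$, speeds and positions need not agree at the two ends.

\smallskip
For the Toda lattice $f(r)=e^r-1$, pure multi-solitons exist for all speeds and are explicit \cite{Hi,To}. For other potentials, solitary waves were obtained by Friesecke and Wattis \cite{FW}. When $V'''(0)\neq0$, Friesecke and Pego \cite{FP1,FP2,FP3,FP4} described the small ones and proved their stability. In the same setting, Mizumachi proved stability in the energy space of one soliton \cite{Mi1} and of ordered trains \cite{Mi3}. He also constructed outgoing multi-solitons and proved their uniqueness \cite{Mi2}. Hoffman and Wayne \cite{HW1,HW2} studied two solitons with opposite directions.

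These works bound from above the distance to a sum of solitons. They do not decide whether an overtaking collision, the phenomenon observed by Zabusky and Kruskal \cite{ZK} in the continuum limit, leaves a remainder. One obstacle is that the chain is very close to being integrable. Its continuum limits are the KdV and modified KdV equations, and the normal form of unidirectional waves is still integrable at second order \cite{GPR}. In case (A), the chain may even agree with the Toda lattice to any finite order.

For the quartic gKdV equation, Martel and Merle proved inelasticity for two very different speeds \cite{MM1} and for two nearly equal speeds \cite{MM2}. Mu\~noz \cite{Mu} classified the nonlinearities with elastic collisions in the first regime. In \cite{MM3}, Martel and Merle reached an explicit range of speeds by a new argument that ignores the collision itself. The interaction of outgoing solitons creates a slowly decaying tail on the right, and a monotonicity formula forbids this tail for ingoing solitons. The present paper rests on this idea.

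\subsection{Statement of the result}

\begin{theorem}\label{th}
Assume {\rm(A)} or {\rm(B)}. There exists $c_*>1$, depending only on $V$, such that every pure multi-soliton of \eqref{fpu} whose speeds at $\pm\infty$ lie in $(1,c_*)$ has $N^+=N^-=1$.
\end{theorem}

\begin{corollary}
Let $V$ be analytic, with $V''(0)>0$ and $V'''(0)\ne0$. Pure multi-solitons with at least two solitons, and with all speeds arbitrarily close to the sound speed, exist if and only if $V$ is a Toda potential.
\end{corollary}

Outgoing and ingoing multi-solitons exist for all speeds in $(1,c_*)$; see Remark~\ref{rk:ex}. To our knowledge, Theorem~\ref{th} is the first proof of inelasticity for overtaking collisions in an FPUT chain.

\smallskip
Set $\om(z)=2\sinh(z/2)$. Given speeds $c_N<\dots<c_1$, define
\begin{equation}\label{defg}
\la_{ij}=2\ka_j(c_i-c_j)\quad(i<j),\qquad \Lambda_i(\ga)=c_i\ga+\om(\ga).
\end{equation}
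Let $\ga_{ij}>0$ solve $\Lambda_i(\ga_{ij})=\la_{ij}$, and put $\ga_*=\min_{i<j}\ga_{ij}$, with $\ga_*=+\infty$ if $N=1$. We take $c_*<2$, so that $\ga_*<\ka_N$ when $N\ge2$. The theorem follows from two statements about multi-solitons with speeds in $(1,c_*)$.

\medskip\noindent(a) \emph{Fast decay for ingoing multi-solitons} (Section~\ref{s3}).

\begin{lemma}\label{le:right}
An ingoing multi-soliton satisfies $e^{\ga n}u(t)\in\ell^2$ for all $t$ and all $0\le\ga<2\ka_N$.
\end{lemma}

\noindent(b) \emph{Slow decay for outgoing multi-solitons} (Sections~\ref{s4} and~\ref{s5}).

\begin{proposition}\label{pr:tail}
An outgoing multi-soliton with $N\ge2$ satisfies $e^{\ga n}u(t)\notin\ell^2$ for all $t$ and all $\ga>\ga_*$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th}]
Suppose that $(N^+,N^-)\ne(1,1)$. The symmetry \eqref{sym} exchanges the two ends, so we may assume $\ga_*^+\le\ga_*^-$. Then $N^+\ge2$. If $N^-\ge2$, then $\ga_*^+\le\ga_*^-<\ka^-_{N^-}$. If $N^-=1$, conservation of energy and $dH(U_c)/dc>0$ (Proposition~\ref{pr:lin}) give $c_1^->c_1^+$, and again $\ga_*^+<\ka^-_{N^-}$. Lemma~\ref{le:right} and Proposition~\ref{pr:tail} are then incompatible.
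\end{proof}

We explain Proposition~\ref{pr:tail} for $N=2$. Near the fast soliton, the slow one acts as a source proportional to $e^{-\la_{12}t}$. One of the free waves with this time dependence in the moving frame is $e^{-\ga_*n-\om(\ga_*)t}$. It travels to the left, so it has no counterpart in KdV equations, and $\ga_*\ll\ka_2$ whatever the ratio $\ka_2/\ka_1$. Where \cite{MM3} builds an approximate solution, we measure the amplitude of this wave with a solution of the dual equation. The amplitude is a positive multiple of an integral $\mathcal R(c_1,c_2)$, and the main step is to show that $\mathcal R$ has a fixed sign. In case (A), an exact comparison with the Toda lattice extracts its first nonzero term. In both cases, analyticity in $\ka_2/\ka_1$ makes the result uniform up to the degenerate ratios $0$ and $1$.

\medskip\noindent\textbf{Comments on the assumptions.}
In case (B) there is also a family of negative solitons, which is covered by replacing $V(r)$ by $V(-r)$. We do not treat trains of mixed signs or mixed directions, nor large solitons. As in \cite{MM3}, the argument gives no lower bound on the size of the defect.

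Below, $C$ and $\delta$ are positive constants that may change from line to line. In Sections~\ref{s3} and~\ref{s5} they may depend on the solution.

\section{Solitons and their linearization}\label{s2}

This section follows the approach of \cite{FP1,FP3,FP4}. We give proofs because we need case (B), and we need uniformity near a double eigenvalue.

\subsection{Green functions}
Note that $\Delta e^{zx}=\om(z)^2e^{zx}$ and $\om(2\ka)=2\ka c$. The symbol of $J$ on $e^{zn}$ is conjugate to $\operatorname{diag}(\om(z),-\om(z))$ by matrices that are bounded, with their inverses, on vertical lines. Hence
\begin{equation}\label{free}
\|e^{\ga n}e^{tJ}v\|\le Ce^{\om(\ga)|t|}\|e^{\ga n}v\|,\qquad \ga\ge0.
\end{equation}
Let $a_c=f'(\phi_c)$. The function $e^{\la t}Y(n-ct)$ solves the linearization of $\ddot r=\Delta f(r)$ when
\begin{equation}\label{eig}
(c\partial_x-\la)^2Y=\Delta(a_cY).
\end{equation}
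Set $D(z)=(cz-\la)^2-\om(z)^2$. We use the variables $\xi=\ka x$, $z=\ka\zeta$, $\la=\ka^3\ell/24$, and the multipliers
$$M_{\ka,\ell}(\zeta)=\frac{\ka^2\om(z)^2}{D(z)},\qquad M_{0,\ell}(\zeta)=\frac{12\zeta}{4\zeta-\zeta^3-\ell}.$$
For $\ell_1>0$, let $\mathcal U(\ell_1)=\{|\ell|<\ell_1,\ \re\ell>-\frac14\}$.

\begin{lemma}\label{le:M}
Fix $\ell_1$ and let $\ka$ be small. For $\ell\in\mathcal U(\ell_1)$, $M_{\ka,\ell}$ has no pole in the strip $-1\le\re\zeta\le-\frac14$. The function $M_{\ka,0}$ is even, and its only poles in $|\re\zeta|\le3$ are simple poles at $\pm2$. On each pole-free vertical line of the respective strip, $|M_{\ka,\ell}|\le C(1+|\zeta|)^{-2}$, and $M_{\ka,\ell}\to M_{0,\ell}$ in $L^1$ as $\ka\to0$, uniformly in $\ell$.
\end{lemma}

\begin{proof}
Locally uniformly in $(\zeta,\ell)$,
$$\frac{\om(z)}{\ka}\to\zeta,\qquad \frac{cz-\la-\om(z)}{\ka^3}\to\frac{4\zeta-\zeta^3-\ell}{24},\qquad \frac{cz-\la+\om(z)}{\ka}\to2\zeta.$$
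Let $\re\zeta$ be bounded, $|\im\zeta|$ large, and $h=|\im z|$. The imaginary parts of $cz-\la-\om$ and $cz-\la+\om$ have moduli at least $\delta h\min(1,h^2)$ and $\delta h$, while $|\om|^2\le C\min(1,h^2)$. Thus $|M_{\ka,\ell}|\le C|\zeta|^{-2}$ there. In the first strip, $\re(4\zeta-\zeta^3)<-\frac12$. For $\ell=0$, $D$ vanishes exactly at $\zeta=0$ (twice) and at $\zeta=\pm2$. Hurwitz's theorem and dominated convergence finish the proof.
\end{proof}

Define
$$G_{\ka,\ell}(\xi)=\frac1{2\pi i}\int_{\re\zeta=-1/2}M_{\ka,\ell}(\zeta)e^{\zeta\xi}\,d\zeta .$$
Moving the line of integration gives
\begin{equation}\label{Gb}
|G_{\ka,\ell}|\le C\min(e^{-\xi/4},e^{-\xi}),\qquad |G_{\ka,0}|\le Ce^{-15|\xi|/8},
\end{equation}
with convergence in these norms as $\ka\to0$. The kernel $G_{\ka,0}$ is even. Moving the line to $\re\zeta=3$, we also get
\begin{equation}\label{Gt}
G_{\ka,0}=g_\ka e^{2\xi}+O(e^{3\xi})\ \text{ on }\R,\qquad g_\ka\to3 .
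\end{equation}

\subsection{Profiles}
Set $S=\sech^2\xi$ and
$$\text{(A): }\ \nu=2,\ \vp_0=S,\ q_0=S;\qquad \text{(B): }\ \nu=1,\ \vp_0=\sech2\xi,\ q_0=2\sech^22\xi.$$
The bounded kernel of $L=-\partial_\xi^2+4-12q_0$ is spanned by $\vp_0'$, and $L(\nu\vp_0+\xi\vp_0')=-8\vp_0$. For $\phi(x)=\ka^\nu\vp(\ka x)$, equation \eqref{prof} for decaying profiles reads
\begin{equation}\label{fix}
\vp=G_{\ka,0}*F_\ka(\vp),\qquad F_\ka(s)=\ka^{-2-\nu}\big(f(\ka^\nu s)-\ka^\nu s\big).
\end{equation}
Let $\cE_\beta$ be the space of even continuous functions with norm $\sup e^{\beta|\xi|}|\cdot|$.

\begin{lemma}\label{le:prof}
For small $\ka$, equation \eqref{fix} has a unique solution $\vp_\ka$ in a fixed small ball of $\cE_0$ centered at $\vp_0$. As $\ka\to0$, $(\vp_\ka,\vp_\ka')\to(\vp_0,\vp_0')$ in the norm of $\cE_{7/4}$, and
\begin{equation}\label{tailphi}
\vp_\ka=\mathsf t_\ka e^{-2|\xi|}+O(e^{-3|\xi|}),\qquad \mathsf t_\ka\to\mathsf t_0>0 .
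\end{equation}
The profile $\phi_c(x)=\ka^\nu\vp_\ka(\ka x)$ and its derivatives depend smoothly on $c$ in the norm $\sup e^{7\ka|x|/4}|\cdot|$, with the weight frozen locally in $c$.
\end{lemma}

\begin{proof}
We have $F_\ka\to\frac12s^2$ in case (A) and $F_\ka\to\frac23s^3$ in case (B), and $\vp_0$ solves the limit equation. Its linearization $1-G_{0,0}*(q_0\,\cdot)$ is a compact perturbation of the identity on $\cE_0$ and on $\cE_{7/4}$. It is injective since $\vp_0'$ is odd. The contraction principle in both spaces gives existence, uniqueness and convergence. The derivative converges because $\zeta M_{\ka,0}$ converges in $L^2$ on the lines $\re\zeta=\pm\frac{15}8$. Since $F_\ka(\vp_\ka)$ converges in $\cE_{7/2}$, \eqref{Gt} gives \eqref{tailphi}. Smoothness follows from the implicit function theorem in the variable $x$ and from \eqref{prof}.
\end{proof}

In case (A), uniqueness shows that these are the waves of \cite{FP1}.

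\subsection{The linearized operator}
Let $q_\ka(\xi)=\ka^{-2}(a_c-1)(\xi/\ka)$, so that $q_\ka\to q_0$ in $\cE_{7/4}$. Let $\cX$ be the space of continuous functions with norm $\sup e^{\xi/2}|\cdot|$, and set
$$K_{\ka,\ell}Y=G_{\ka,\ell}*(q_\ka Y).$$
By \eqref{Gb}, these operators are compact on $\cX$, holomorphic in $\ell$, and converge in norm as $\ka\to0$. We shall use the functions
\begin{align*}
\text{(A): }\quad W_m&=-\tfrac1{2m}\partial_\xi\big[e^{-2m\xi}(m+\tanh\xi)^2\big],\\
\text{(B): }\quad W_m&=-\tfrac1{2m}\partial_\xi\big[e^{-2m\xi}(1+m^2+2m\tanh2\xi)\big].
\end{align*}
They come from the two-soliton solutions of KdV and modified KdV (compare \cite{PW}). Direct differentiation gives
\begin{equation}\label{Wm}
\partial_\xi LW_m=-8m(1-m^2)W_m,\qquad \lim_{\xi\to\pm\infty}e^{2m\xi}W_m=(1\pm m)^2 .
\end{equation}

\begin{lemma}\label{le:K}
Fix $\ell_1$ and let $\ka$ be small.
\begin{itemize}
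\item[(i)] The operator $1-K_{\ka,\ell}$ is invertible for $\ell\in\mathcal U(\ell_1)\setminus\{0\}$. The kernel of $1-K_{\ka,0}$ is spanned by $\vp_\ka'$.
\item[(ii)] Let $\Sigma_{\ka,\ell}\in\cX$ be holomorphic in $\ell$ and uniformly convergent as $\ka\to0$, with $\Sigma_{\ka,0}$ even. Then $\ell(1-K_{\ka,\ell})^{-1}\Sigma_{\ka,\ell}$ is holomorphic on $\mathcal U(\ell_1)$ and converges uniformly as $\ka\to0$. Its value at $\ell=0$ is a multiple of $\vp_\ka'$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. The limit operator.} A fixed point of $K_{0,\ell}$ solves $(\partial_\xi L-\ell)Y=0$. For $\re\ell\ge-\frac14$, the equation $4\zeta-\zeta^3=\ell$ has one root $\zeta=-2m$ with $\re\zeta<-1$, and its other roots have $\re\zeta>-\frac14$. By standard ODE asymptotics, $Y$ is a multiple of $W_m$. By \eqref{Wm}, $W_m\in\cX$ only if $m=1$, that is, $\ell=0$. In that case $W_1$ is a multiple of $\vp_0'$. By perturbation, the lemma holds outside any fixed neighborhood of $\ell=0$. Moreover, $1-K_{\ka,0}$ is uniformly invertible on the even functions of $\cX$.

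\emph{Step 2. The Jordan chain.} Let $e_0=\vp_\ka'$ and $e_1=-\frac1{24}\ka^{2-\nu}\partial_c\phi_c(\xi/\ka)$. Differentiate the profile equation in $x$ and in $c$, and use $\partial_cD=-z\partial_\la D$. This gives
$$(1-K_{\ka,0})e_0=0,\qquad (1-K_{\ka,0})e_1=\partial_\ell K_{\ka,\ell}|_{\ell=0}\,e_0 .$$
Since $e_1$ is even, it converges in $\cX$. The limit solves $\partial_\xi Le_1=\vp_0'$, so
\begin{equation}\label{e1}
e_1\to-\tfrac18(\nu\vp_0+\xi\vp_0'),\qquad \int\vp_0(\nu\vp_0+\xi\vp_0')=(\nu-\tfrac12)\int\vp_0^2>0 .
\end{equation}
Thus $(1-K_{\ka,\ell})(e_0+\ell e_1)=\ell^2n_{\ka,\ell}$, with $n_{\ka,\ell}$ holomorphic and convergent.

We claim that $n_{0,0}$ is not in the range of $1-K_{0,0}$. Otherwise, at $\ka=0$, there is $e_2\in\cX$ with $(1-K_{0,\ell})(e_0+\ell e_1+\ell^2e_2)=O(\ell^3)$. Applying $\partial_\xi(4-\partial_\xi^2)-\ell$ gives $\partial_\xi Le_2=e_1$. Pairing with $\vp_0$ contradicts \eqref{e1}.

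\emph{Step 3. Inversion near $\ell=0$.} Let $\cX_0=\{Z\in\cX:Z(1)=Z(-1)\}$, a complement of $e_0$. The map
$$\mathbb C\times\cX_0\ni(s,Z)\mapsto s\,n_{\ka,\ell}+(1-K_{\ka,\ell})Z\in\cX$$
is Fredholm of index zero, and it is injective at $\ka=\ell=0$. It is therefore invertible for small $\ka$ and $\ell$. If $(s,Z)$ is the preimage of $\Sigma$, then
$$(1-K_{\ka,\ell})\big[s\ell^{-2}(e_0+\ell e_1)+Z\big]=\Sigma\qquad(\ell\ne0).$$
This proves (i). If $\Sigma_{\ka,0}$ is even, it is the image of an even function, so $s=0$ at $\ell=0$. This proves (ii).
\end{proof}

In case (A), the next statement is due to Friesecke and Pego \cite{FP3,FP4}. Appendix~\ref{app} proves it in both cases.

\begin{proposition}\label{pr:lin}
For $c$ close to $1$, $dH(U_c)/dc>0$. Let $y(t)=ct+\rho$, let $\mathcal F(t,s)$ be the flow of $\dot v=JH''(U_c(\cdot-y(t)))v$, and set $|v|_t=\|e^{\ka(n-y(t))/2}v\|$. There are projections $P(t)$ onto the span of $\partial_xU_c(\cdot-y(t))$ and $\partial_cU_c(\cdot-y(t))$, uniformly bounded for $|\cdot|_t$ and commuting with the flow, such that for $t\ge s$,
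$$|\mathcal F(t,s)(1-P(s))v|_t\le Ce^{-\delta(t-s)}|v|_s,\qquad |\mathcal F(t,s)v|_t\le C(1+t-s)|v|_s .$$
\end{proposition}

\section{Decay estimates for ingoing multi-solitons}\label{s3}

For a multi-soliton, we write $y_j(t)=c_jt+\rho_j$, $x_j=n-y_j(t)$ and $U_j=U_{c_j}(x_j)$. In this section $u$ is ingoing and $t\le-t_0$, with $t_0$ large. The solitons of index $i>j$ then lie to the right of soliton $j$. Since $c_*$ is close to $1$, $V(r_n)$ is comparable to $r_n^2$.

\subsection{Monotonicity result}
The following is a variant of the virial lemma of \cite{Mi1}.

\begin{lemma}\label{le:mono}
Fix $j$ and $0<\beta<2\ka_j$, and let $\Psi(x)=\frac12(1+\tanh\beta x)$. Set $\eta=\frac12(c_j-c_{j+1})$ if $j<N$, and $\eta=\infty$ if $j=N$. For $0\le d\le\eta|t|$,
$$\sum_n\Big[\Psi(x_j-d)\tfrac12p_n^2+\Psi(x_j+\tfrac12-d)V(r_n)\Big](t)\le\sum_{i>j}H(U_{c_i})+Ce^{-2\beta d}.$$
\end{lemma}

\begin{proof}
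Let $c_\beta=\om(\beta)/\beta<c_j$. Choose $\bar c\in(c_\beta,c_j)$, with $\bar c>c_{j+1}$ if $j<N$. For $s\le t$, let $y(s)=y_j(t)+d+\bar c(s-t)$. Let $I(s)$ be the sum in the statement, computed at time $s$ with $n-y(s)$ in place of $x_j-d$. We have the identity
$$\Psi(x+\tfrac12)-\Psi(x)=\tfrac12c_\beta\big(\Psi'(x)\Psi'(x+\tfrac12)\big)^{1/2}.$$
Summation by parts and the Cauchy--Schwarz inequality give
$$\dot I\le\frac{c_\beta-\bar c}2\sum_n\Psi'(n-y)p_n^2+\sum_n\Psi'(n+\tfrac12-y)\Big(\frac{c_\beta}2f(r_n)^2-\bar cV(r_n)\Big).$$
The last bracket is nonpositive when $r_n$ is small. By \eqref{multi}, this is the case unless $n$ is at bounded distance from some $y_i(s)$. For all $i$, $|y(s)-y_i(s)|\ge d+\delta(t-s)-C$. Hence $\dot I\le Ce^{-2\beta d-\delta(t-s)}$. Finally, $I(s)\to\sum_{i>j}H(U_{c_i})$ as $s\to-\infty$.
\end{proof}

\subsection{Proof of Lemma~\ref{le:right}}
Taking $j=N$ gives $|u_n(-t_0)|\le Ce^{-\beta n}$ for $n\ge0$ and any $\beta<2\ka_N$. Gronwall's lemma propagates the weighted norms to all times. \qed

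\subsection{Rate of convergence}
The next lemma is an analogue of a result of Martel \cite{Ma} for gKdV; see also \cite{Mi2}.

\begin{lemma}\label{le:exp}
An ingoing multi-soliton satisfies $\|u(t)-\sum_jU_j\|\le Ce^{-\delta|t|}$ as $t\to-\infty$. By \eqref{sym}, an outgoing one satisfies the same bound as $t\to+\infty$.
\end{lemma}

\begin{proof}
We show by descending induction on $j$ that, for some $\eta_j>0$,
\begin{equation}\label{win}
\|u(t)-U_j\|_{\ell^2(|x_j|\le\eta_j|t|)}\le Ce^{-\delta|t|}.
\end{equation}
The lemma follows: since $H(u)=\sum_jH(U_{c_j})$, the energy outside these windows is then exponentially small.

Assume \eqref{win} for the indices $i>j$, and apply Lemma~\ref{le:mono} with $\beta=\ka_j$. The windows of index $i>j$, shrunk if necessary, contribute at least $\sum_{i>j}H(U_{c_i})-Ce^{-\delta|t|}$ to the left-hand side. All terms are nonnegative, so for some small $\eta'>0$,
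\begin{equation}\label{ptw}
|u_n(t)|\le Ce^{-\ka_jx_j}\qquad\text{for }0\le x_j\le2\eta'|t| .
\end{equation}
Let $\tilde u=\chi(x_j/(\eta'|t|))u$, where $\chi$ is smooth, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. We use $|\cdot|_t$ and $P(t)$ from Proposition~\ref{pr:lin} for the soliton $U_j$. By \eqref{ptw} and \eqref{multi},
$$|\partial_t\tilde u-JH'(\tilde u)|_t\le Ce^{-\delta|t|},\qquad \|\tilde u-U_j\|+|\tilde u-U_j|_t\to0 .$$

The implicit function theorem gives $C^1$ functions $c(t)$ and $y(t)$, with $c\to c_j$ and $y-y_j\to0$, such that $v=\tilde u-U_{c}(\cdot-y)$ satisfies $Pv=0$. Then
$$\dot v=JH''(U_j)v+\big[(\dot y-c)\partial_xU_c-\dot c\,\partial_cU_c\big](\cdot-y)+e,\qquad |e|_t\le o(1)|v|_t+Ce^{-\delta|t|}.$$
Since $P$ commutes with the flow and $Pv=0$, the projection $P$ annihilates the sum of the last two terms. Thus $|\dot y-c|+|\dot c|\le C|e|_t$. As $|v|_t$ is bounded, Duhamel's formula from $-\infty$ gives
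$$|v(t)|_t\le C\int_{-\infty}^te^{-\delta(t-s)}\big(o(1)|v(s)|_s+e^{-\delta|s|}\big)\,ds .$$
Taking the supremum over earlier times, we find that $|v|_t$ is exponentially small. So are $\dot c$ and $\dot y-c$, and, after integration from $-\infty$, $c-c_j$ and $y-y_j$. Hence $|\tilde u-U_j|_t\le Ce^{-\delta|t|}$, which gives \eqref{win} for small $\eta_j$.
\end{proof}

\section{Construction of the dual profile and sign of the tail}\label{s4}

\subsection{The dual profile}
For $\ell\in\mathcal U(4)$, let $\ga=O(\ka^3)$ be the small root of $c\ga+\om(\ga)=\la$. It is holomorphic in $\ell$. For $\ell\ne0$, set
\begin{equation}\label{defY}
\cY_{\ka,\ell}=e^{\ga\xi/\ka}+(1-K_{\ka,\ell})^{-1}\big[G_{\ka,\ell}*(q_\ka e^{\ga\xi/\ka})\big],\qquad Y(x)=\cY_{\ka,\ell}(\ka x).
\end{equation}
Then $Y$ solves \eqref{eig}. By Lemma~\ref{le:K}, $\ell(\cY_{\ka,\ell}-e^{\ga\xi/\ka})$ is holomorphic with values in $\cX$, converges as $\ka\to0$, and is a multiple of $\vp_\ka'$ at $\ell=0$. In the limit,
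\begin{equation}\label{Y0}
(\partial_\xi L-\ell)(\cY_{0,\ell}-1)=12q_0' .
\end{equation}

\begin{lemma}\label{le:X}
Let $\ka$ be small and $0<\ell<4$. There are a real function $X\in C^2(\R)$ and a number $T>\frac12$, continuous in $\ell$, such that
$$(c\partial_x-\la)^2X=a_c\Delta X,\qquad \Delta X=\om(\ga)^2Y .$$
Moreover, $e^{-\ga x}X$ tends to $1$ at $+\infty$ and to $T$ at $-\infty$. The convergence is exponential, holds with two derivatives, and is locally uniform in $\ell$.
\end{lemma}

\begin{proof}
Let $h=(a_c-1)Y$. Its transform $\hat h(z)=\int he^{-zx}dx$ is holomorphic for $|\re z|\le\ka$, where $|\hat h|\le C\ka/\ell$. Define
$$X(x)=e^{\ga x}+\frac{\om(\ga)^2}{2\pi i}\int_{\re z=-\ka/2}\frac{\hat h(z)}{D(z)}e^{zx}\,dz .$$
The two equations follow from \eqref{defY}, and $X-e^{\ga x}=O(e^{-\ka x/2})$.

A zero of $D$ satisfies $|c\re z-\la|=|\om(\re z)\cos(\frac12\im z)|$. This is impossible for $-\ka/2\le\re z<\ga$. For $\re z=\ga$ it forces $\sin(\frac12\im z)=0$, and then the imaginary part of the equation gives $z=\ga$. So the line can be moved to $\re z=\ga+\delta$, crossing only the simple zero $\ga$. Since $D'(\ga)=-2\om(\ga)(c+\cosh\frac\ga2)$, we get $X=Te^{\ga x}+O(e^{(\ga+\delta)x})$ with
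$$T=1+\frac{\om(\ga)\hat h(\ga)}{2(c+\cosh\frac\ga2)}=1+O(\ka^4).$$
Here we used $\om(\ga)\le\la=\ka^3\ell/24$. Both remainders solve $D(\partial_x)Z=\om(\ga)^2h$, which gives the bounds on their derivatives.
\end{proof}

\subsection{The tail coefficient}
Let $1<c'<c$ and $m=\ka'/\ka\in(0,1)$. The value $\la=2\ka'(c-c')$ corresponds to
$$\ell=\ell_\ka(m)=48\ka^{-3}(m\sinh\ka-\sinh m\ka)\ \xrightarrow[\ka\to0]{}\ \ell_0(m)=8m(1-m^2).$$
In particular, $0<\ell<4$ for small $\ka$. With this value of $\ell$, define
$$\mathcal R(c,c')=\int(a_c-1)e^{-2\ka'x}Y\,dx=\ka\,\cI_\ka(m),\qquad \cI_\ka(m)=\int q_\ka e^{-2m\xi}\cY_{\ka,\ell_\ka(m)}\,d\xi .$$
The integral converges by \eqref{tailphi} and Lemma~\ref{le:X}.

\begin{proposition}\label{pr:sign}
If $c_*$ is close enough to $1$, then for all $1<c'<c<c_*$ we have $b\,\mathcal R(c,c')<0$ in case {\rm(A)}, and $\mathcal R(c,c')<0$ in case {\rm(B)}.
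\end{proposition}

Fix a thin complex neighborhood $\mathcal O$ of $[0,1]$, contained in $\{-\frac18<\re m<\frac98\}$, such that $\ell_0(\overline{\mathcal O})\subset\mathcal U(4)$. For small $\ka$, the only zeros of $\ell_\ka$ in $\overline{\mathcal O}$ are simple zeros at $0$ and $1$. Since $\int q_\ka\vp_\ka'=0$, we have, for fixed $\ka$,
\begin{equation}\label{zero0}
\lim_{m\to0}\ell_\ka(m)\cI_\ka(m)=0 .
\end{equation}
Let $I_j(m)=\int S^je^{-2m\xi}d\xi$. From $(S^j)'=-2jS^j\tanh\xi$ and $(S^j)''=4j^2S^j-2j(2j+1)S^{j+1}$, we obtain
\begin{equation}\label{rec}
\int S^je^{-2m\xi}\tanh\xi\,d\xi=-\frac mjI_j,\qquad I_{j+1}=\frac{2(j^2-m^2)}{j(2j+1)}I_j .
\end{equation}

\subsection{Proof of Proposition~\ref{pr:sign} in case (B)}
Here $q_\ka$ converges in $\cE_{7/2}$. Hence $\ell_\ka\cI_\ka$ is holomorphic on $\mathcal O$ and converges uniformly. By \eqref{zero0} and the maximum principle, $\ell_\ka\cI_\ka/m$ converges uniformly on $[0,1]$ to $\ell_0\cI_0/m$.

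To compute the limit, let $0<m<1$ and $\Xi=-(1-m)^{-2}e^{-2m\xi}(1+\tanh2\xi)$. Then $\Xi'=(1-m)^{-2}W_m-e^{-2m\xi}$, and \eqref{Wm} gives
$$L\Xi'+\ell_0\Xi=12q_0e^{-2m\xi}.$$
Pair this equation with $\cY_{0,\ell_0}-1$ and use \eqref{Y0}. We get $\int q_0e^{-2m\xi}(\cY_{0,\ell_0}-1)=\int q_0\Xi'$. By \eqref{rec} in the variable $2\xi$,
$$\cI_0(m)=\frac1{(1-m)^2}\int q_0W_m=-\frac{1+m}{3(1-m)}\,I_1\Big(\frac m2\Big).$$
Thus $\ell_0\cI_0/m=-\frac83(1+m)^2I_1(m/2)$, which is negative on the closed interval $[0,1]$. \qed

\subsection{Proof of Proposition~\ref{pr:sign} in case (A)}
We compare $\phi_c$ with the Toda soliton of the same speed, as Hoffman and Wayne \cite{HW3} did to prove stability. We translate the Toda soliton so that the two left tails agree. Let $\varepsilon_\ka=b\ka^{2k-4}$.

\begin{lemma}\label{le:toda}
There is $\xi_\ka\to0$ such that, with
$$\psi(x)=\log\big(1+\sinh^2\ka\,\sech^2(\ka x+\xi_\ka)\big),\qquad d_\ka(\xi)=\frac{(a_c-e^\psi)(\xi/\ka)}{\ka^2\varepsilon_\ka},$$
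we have $|d_\ka|\le C\min(e^{3\xi},e^{-\xi})$ and $d_\ka\to kS^{k-1}+\Phi$ pointwise, where $L\Phi=12S^k$.
\end{lemma}

\begin{proof}
The function $\vp^T_\ka=\ka^{-2}\log(1+S\sinh^2\ka)$ solves \eqref{fix} with $e^r-1$ in place of $f$. Therefore $\Phi_\ka=(\vp_\ka-\vp_\ka^T)/\varepsilon_\ka$ solves
$$\Phi_\ka=G_{\ka,0}*\big(\tilde q_\ka\Phi_\ka+(1+O(\ka^2))\vp_\ka^k\big),\qquad \tilde q_\ka\to S\ \text{ in }\cE_{7/4}.$$
By the invertibility used in Lemma~\ref{le:prof}, $\Phi_\ka$ converges in $\cE_{7/4}$ to a solution of $L\Phi=12S^k$. The bracket then converges in $\cE_{7/2}$. By \eqref{Gt}, $\Phi_\ka=\mathsf d_\ka e^{2\xi}+O(e^{3\xi})$ with $\mathsf d_\ka$ convergent.

We have $\vp^T_\ka=4\ka^{-2}(\sinh\ka)^2e^{2\xi}+O(e^{4\xi})$, and this expansion can be differentiated. Choose $\xi_\ka$ so that $\vp_\ka^T(\cdot+\xi_\ka)$ and $\vp_\ka$ have the same coefficient of $e^{2\xi}$. Then $\xi_\ka/\varepsilon_\ka$ converges. Hence $(\vp_\ka-\vp^T_\ka(\cdot+\xi_\ka))/\varepsilon_\ka$ is bounded by $C\min(e^{3\xi},e^{-\xi})$. Its limit $\Phi$ differs from $\lim\Phi_\ka$ by a multiple of $S'\in\ker L$. To conclude, write
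$$a_c-e^\psi=kb\phi_c^{k-1}+O(\phi_c^k)+(e^{\phi_c}-e^\psi).\qedhere$$
\end{proof}

\emph{Step 1. An exact identity.} The Toda equation $\partial_t^2\log\tau=e^{\Delta\log\tau}-1$ has the two-soliton solution \cite{Hi,To}
$$\tau=1+E_1+sE_2(1+\mathsf AE_1),\qquad \mathsf A=\frac{\sinh^2\frac{\ka-\ka'}2}{\sinh^2\frac{\ka+\ka'}2},$$
where $E_1=e^{-2\ka(n-ct)-2\xi_\ka}$ and $E_2=e^{-2\ka'(n-c't)}$. Differentiating at $s=0$, we find that
$$\Theta=\Theta_1+\frac{\mathsf A}{1-\mathsf A}e^{-2\ka'x},\qquad \Theta_1=\tfrac12e^{-2\ka'x}\big(1+\tanh(\ka x+\xi_\ka)\big),$$
solves $(c\partial_x+\la)^2\Theta=e^\psi\Delta\Theta$. Moreover,
$$\Delta\Theta=\Delta\Theta_1+\ka^2\mathsf b_\ka e^{-2\ka'x},\qquad \mathsf b_\ka(m)=\frac{4\sinh^2\frac{(1-m)\ka}2\,\sinh m\ka}{\ka^2\sinh\ka}.$$
Since $(c\partial_x+\la)^2-\Delta$ annihilates $e^{-2\ka'x}$, it follows that
$$\big[(c\partial_x+\la)^2-a_c\Delta\big]\Theta_1=-(a_c-e^\psi)\Delta\Theta+\ka^2\mathsf b_\ka(a_c-1)e^{-2\ka'x}.$$
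The function $\Theta_1$ decays exponentially on both sides, and $|Y|\le Ce^{\ga x}$ with $\ga<2\ka'$. By \eqref{eig}, the left-hand side is therefore orthogonal to $Y$. With $\mathcal W_{\ka,m}(\xi)=\ka^{-2}(\Delta\Theta)(\xi/\ka)$, this reads
\begin{equation}\label{exact}
\mathsf b_\ka(m)\,\cI_\ka(m)=\varepsilon_\ka\Gamma_\ka(m),\qquad \Gamma_\ka(m)=\int d_\ka\,\mathcal W_{\ka,m}\,\cY_{\ka,\ell_\ka(m)}\,d\xi,
\end{equation}
for $0<m<1$. Since $\mathsf b_\ka>0$, it remains to show that $\Gamma_\ka<0$ on $(0,1)$.

\smallskip
\emph{Step 2. The limit.} The function $\mathcal W_{\ka,m}$ is holomorphic in $m\in\mathcal O$, is bounded by $C|e^{-2m\xi}|$, and converges to $mW_m$. By Lemma~\ref{le:toda}, $\ell_\ka\Gamma_\ka$ is holomorphic on $\mathcal O$ and converges uniformly to a limit $\ell_0\Gamma_0$. The matching of the left tails is what allows us to pass beyond $m=1$.

By \eqref{Y0}, $\cY_{0,\ell}=1-12S'/\ell$. Differentiating $L\Phi=12S^k$ gives $L\Phi'=12(kS^{k-1}+\Phi)S'$. For $0<m<1$, \eqref{Wm} then yields
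$$\frac{12}{\ell_0}\int(kS^{k-1}+\Phi)S'W_m=-\frac1{\ell_0}\int\Phi\,\partial_\xi LW_m=\int\Phi W_m .$$
Thus $\Phi$ cancels, and $\Gamma_0=km\int S^{k-1}W_m$. One integration by parts and \eqref{rec} give $\int S^jW_m=-\frac{j-1}{j+1}(1-m^2)I_j$. Hence
\begin{equation}\label{G0}
\frac{\Gamma_0(m)}{\ell_0(m)}=-\frac{k-2}8\,I_{k-1}(m)<0\qquad\text{on }[0,1].
\end{equation}

\emph{Step 3. The endpoints.} Fix $\ka$. We claim that $\Gamma_\ka(m)\to0$ as $m\downarrow0$ and as $m\uparrow1$. Since $\mathsf b_\ka/\ell_\ka=O(1-m)$ on $(0,1)$, by \eqref{exact} and \eqref{zero0} it suffices to prove
\begin{equation}\label{zero1}
\lim_{m\uparrow1}(1-m)\ell_\ka(m)\cI_\ka(m)=0 .
\end{equation}
For $\ell\ge0$, the line defining $G_{\ka,\ell}$ can be moved to the imaginary axis. There $|M_{\ka,\ell}|\le|M_{\ka,0}|\in L^1$, so $G_{\ka,\ell}\to G_{\ka,0}$ uniformly on $\R$ as $\ell\downarrow0$. Now
$$\ell\cY_{\ka,\ell}=\ell e^{\ga\xi/\ka}+G_{\ka,\ell}*(q_\ka\,\ell\cY_{\ka,\ell}),$$
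and $q_\ka\ell\cY_{\ka,\ell}\to s\,q_\ka\vp_\ka'$ in $L^1$ for some constant $s$. Thus $\ell\cY_{\ka,\ell}\to s\vp'_\ka$ uniformly on $\xi<0$. Since $|q_\ka|\le Ce^{-2|\xi|}$,
$$|\ell_\ka\cI_\ka|\le C+C\int_{-\infty}^0e^{2(1-m)\xi}\big(|s\vp_\ka'|+o(1)\big)\,d\xi\le C+\frac{o(1)}{1-m}.$$
This is \eqref{zero1}.

\smallskip
\emph{Step 4. Conclusion.} By Step 3, the meromorphic function $\Gamma_\ka$ vanishes at $0$ and $1$. So $\Gamma_\ka/\ell_\ka$ is holomorphic on $\mathcal O$. It converges on a contour surrounding $[0,1]$, and therefore uniformly on $[0,1]$. By \eqref{G0}, it is negative there for small $\ka$. \qed

\section{Tail of an outgoing multi-soliton}\label{s5}

We now prove Proposition~\ref{pr:tail}. Let $u$ be outgoing with $N\ge2$, defined for $t\ge0$ after a time translation. Write $R_j=\phi_{c_j}(x_j)$, $a_j=f'(R_j)$ and $v=u-\sum_jU_j$, and let $w$ be the first component of $v$. Then
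\begin{equation}\label{eqw}
f(r)-\sum_jf(R_j)=w+\sum_j(a_j-1)w+E+Q,
\end{equation}
where $E=f(\sum_jR_j)-\sum_jf(R_j)$ and
$$|E|\le C\sum_{i<j}|R_iR_j|,\qquad |Q|\le C|w|\Big(|w|+\sum_{i<j}|R_iR_j|\Big).$$
With $B_jv=J((a_j-1)w,0)$, the equation of $v$ is
$$\dot v=Jv+\sum_jB_jv+J(E+Q,0).$$
Set $\theta=\ga n+\om(\ga)t$ and $\|v\|_{\ga,t}=\|e^\theta v\|$. By H\"older's inequality and the convexity of $\om$, $\log\|v\|_{\ga,t}$ is convex in $\ga\ge0$.

We argue by contradiction. Suppose that $e^{\bar\ga n}u(t)\in\ell^2$ at some time, for some $\bar\ga>\ga_*$. We may take $\bar\ga<\ka_N$. Gronwall's lemma gives a constant $C_1$ such that
\begin{equation}\label{gron}
\|v(t)\|_{\bar\ga,t}\le Ce^{C_1t},\qquad t\ge0 .
\end{equation}

\subsection{Weighted estimates}

\begin{lemma}\label{le:back}
Let $0\le\ga\le\ka_N$. For $t\le s$, solutions of $\dot z=(J+B_j)z$ satisfy
$$\|z(t)\|_{\ga,t}\le C(1+s-t)^3\|z(s)\|_{\ga,s}.$$
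\end{lemma}

\begin{proof}
Assume $\|z(s)\|_{\ga,s}=1$, and write $z=z_0+z_1$ with $z_0=e^{(t-s)J}z(s)$. By \eqref{free}, $\|z_0(t)\|_{\ga,t}\le C$. Note that $e^\theta$ is a constant multiple of $e^{\ga x_j+\Lambda_j(\ga)t}$, and that $|a_j-1|\le Ce^{-2\ka_j|x_j|}$. Hence $\|e^{-\ka_jx_j/2}B_jz_0(t)\|\le Ce^{-\Lambda_j(\ga)t}$.

The function $z_1$ solves $\dot z_1=(J+B_j)z_1+B_jz_0$, with $z_1(s)=0$. Proposition~\ref{pr:lin}, reflected by \eqref{sym}, gives
$$\|e^{-\ka_jx_j/2}z_1(t)\|\le C(1+s-t)^2e^{-\Lambda_j(\ga)t}.$$
Thus $\|B_jz(t)\|_{\ga,t}\le C(1+s-t)^2$. Duhamel's formula for the free flow and \eqref{free} finish the proof.
\end{proof}

\begin{lemma}\label{le:w}
For $0\le\ga<\ga_*$, let $\sigma(\ga)=\min_{i<j}(\la_{ij}-\Lambda_i(\ga))>0$. Then
$$\|v(t)\|_{\ga,t}\le C_\ga e^{-\sigma(\ga)t}.$$
\end{lemma}

\begin{proof}
For $i<j$, the bound $|R_j|\le Ce^{-2\ka_jx_j}$ gives
\begin{equation}\label{RR}
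e^\theta|R_iR_j|\le Ce^{-2\ka_i|x_i|-(2\ka_j-\ga)x_i}\,e^{-(\la_{ij}-\Lambda_i(\ga))t}.
\end{equation}
So $\|E\|_{\ga,t}\le Ce^{-\sigma(\ga)t}$.

Suppose first that $Z(t)=\|v(t)\|_{\ga,t}$ decays at some exponential rate $\delta>0$. Take a smooth partition of unity $\sum_j\chi_j=1$ on $\R$, with $\chi_j=1$ near $c_j$ and $\chi_j'$ compactly supported. By Lemma~\ref{le:exp}, $|Q|\le Ct^{-1}|w|$. Therefore $\chi_j(n/t)v$ solves $\dot z=(J+B_j)z$ up to an error of norm at most $C(t^{-1}Z+e^{-\sigma(\ga)t})$. By Lemma~\ref{le:back},
\begin{equation}\label{duh}
Z(t)\le C\int_t^\infty(1+s-t)^3\big(s^{-1}Z(s)+e^{-\sigma(\ga)s}\big)\,ds .
\end{equation}
For $t_0$ large, the integral operator acting on $Z$ has norm at most $\frac12$ on both $e^{-\delta t}L^\infty(t_0,\infty)$ and $e^{-\sigma(\ga)t}L^\infty(t_0,\infty)$. Iterating \eqref{duh} gives the stated bound.

By Lemma~\ref{le:exp}, this applies to $\ga=0$. If the bound holds for some $\ga$, then convexity and \eqref{gron} give exponential decay for all exponents in
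$$\Big[\ga,\ \ga+\frac{\sigma(\ga)}{\sigma(\ga)+C_1}(\bar\ga-\ga)\Big).$$
Since $\sigma$ is continuous and positive on $[0,\ga_*)$, every $\ga<\ga_*$ is reached in finitely many steps.
\end{proof}

\begin{remark}\label{rk:ex}
The same estimate produces outgoing multi-solitons for all parameters with speeds in $(1,c_*)$. Solve \eqref{fpu} backward from $v(t_1)=0$. As long as $\|v(s)\|\le1/s$, inequality \eqref{duh} holds with $\ga=0$ and with the integral restricted to $[t,t_1]$. Thus $\|v(t)\|\le Ce^{-\sigma(0)t}$ on $[t_0,t_1]$, with $C$ and $t_0$ independent of $t_1$. Then let $t_1\to\infty$ along a sequence for which every coordinate converges.
\end{remark}

\subsection{End of the proof of Proposition~\ref{pr:tail}}
Let $\ga\in[\frac12\ga_*,\ga_*)$. In Steps 1 and 2, the constants are uniform in $\ga$.

\smallskip
\emph{Step 1. The test function.} For $i<N$ we have $\Lambda_i(\ga)\le\la_{i,i+1}$, so Lemma~\ref{le:X} applies with $c=c_i$ and $\la=\Lambda_i(\ga)$. Denote the resulting objects by $X_i$, $Y_i$, $T_i$, and set
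$$Z(t,n)=e^\theta\prod_{i<N}e^{-\ga x_i}X_i(x_i).$$
Then $|Z|+|\dot Z|+|\Delta Z|\le Ce^\theta$. If only the factor of index $i$ is kept, $Z$ solves $\ddot Z=a_i\Delta Z$ exactly.

Consider the sites for which $y_i$ is the nearest of $y_1,\dots,y_{N-1}$. There, the factor of index $l\ne i$ equals $T_l$ if $l<i$, and $1$ if $l>i$. The error is $O(e^{-\delta t-\delta|x_i|})$, with two time derivatives, and $a_l-1$ obeys the same bound. Hence
\begin{equation}\label{Zerr}
\Big|\ddot Z-\Big(1+\sum_{i<N}(a_i-1)\Big)\Delta Z\Big|\le Ce^{\theta-\delta t}\sum_{i<N}e^{-\delta|x_i|}.
\end{equation}
Also, for $|x_i|\le\delta t$,
\begin{equation}\label{Zloc}
\Delta Z=e^\theta\Big[\om(\ga)^2\Big(\prod_{l<i}T_l\Big)e^{-\ga x_i}Y_i(x_i)+O(e^{-\delta t})\Big].
\end{equation}

\emph{Step 2. Variation of the pairing.} Let
$$\Omega_\ga(t)=\sum_n(\dot wZ-w\dot Z).$$
By \eqref{eqw}, \eqref{Zerr} and Lemma~\ref{le:exp},
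\begin{equation}\label{Om}
\Big|\dot\Omega_\ga-\sum_nE\,\Delta Z\Big|\le Ce^{-\delta t}\|v\|_{\ga,t}+Ce^{\Lambda_N(\ga)t}\|v\| ,
\end{equation}
where the last term comes from $(a_N-1)w$. It is exponentially small by Lemma~\ref{le:w}, because $\sigma(0)\ge\Lambda_{N-1}(\ga_*)>\Lambda_N(\ga_*)$.

For the other term, interpolate between \eqref{gron} and Lemma~\ref{le:w} at a fixed exponent $\ga'<\ga_*$. If $\ga'$ is close enough to $\ga_*$, we get $\|v\|_{\ga,t}\le Ce^{\delta t/2}$ for all $\ga\in[\ga',\ga_*)$, with $\delta$ as in \eqref{Om}. For these $\ga$, the right-hand side of \eqref{Om} is exponentially small, uniformly in $\ga$.

Next, $f(s+s')-f(s)-f(s')=(f'(s)-1)s'+O(|s|s'^2)$. Apply this with $s=R_i$ and $s'=\sum_{j>i}R_j$, sum over $i$, and use \eqref{tailphi}. For small $\delta$,
$$E=\sum_{i<j}\ka_j^\nu\mathsf t_{\ka_j}(a_i-1)e^{-2\ka_jx_j}+O\Big(\sum_{i<j}e^{-2\ka_i|x_i|}e^{-(2\ka_j+\delta)x_j}\Big).$$
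As in \eqref{RR}, the remainder contributes $O(e^{-\delta t})$ to $\sum_nE\,\Delta Z$. So do the sites $|x_i|>\delta t$ in the main term of index $(i,j)$. By \eqref{Zloc}, we arrive at
\begin{equation}\label{main}
\dot\Omega_\ga(t)=\sum_{i<j}C_{ij}(\ga)\,e^{-(\la_{ij}-\Lambda_i(\ga))t}P_{ij}(\ga,t)+O(e^{-\delta t}),
\end{equation}
where
\begin{align*}
C_{ij}(\ga)&=\ka_j^\nu\mathsf t_{\ka_j}\,\om(\ga)^2\,e^{\ga\rho_i-2\ka_j(\rho_i-\rho_j)}\prod_{l<i}T_l>0,\\
P_{ij}(\ga,t)&=\sum_n\big(a_{c_i}(x_i)-1\big)e^{-2\ka_jx_i}Y_i(x_i).
\end{align*}
The function $P_{ij}$ is bounded and $1/c_i$-periodic in $t$. Its mean is $\int(a_{c_i}-1)e^{-2\ka_jx}Y_i\,dx$. This mean is continuous in $\ga$ up to $\ga_*$, and its value at $\ga_*$ is $\mathcal R(c_i,c_j)$ if $\ga_{ij}=\ga_*$.

\smallskip
\emph{Step 3. The contradiction.} Fix $\ga<\ga_*$. By the convexity of $\om$ and the Cauchy--Schwarz inequality, for small $\epsilon>0$,
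$$|\Omega_\ga(t)|\le C\sum_ne^\theta|v_n|\le C_\epsilon\big(\|v\|_{\ga-\epsilon,t}+\|v\|_{\ga+\epsilon,t}\big).$$
By Lemma~\ref{le:w}, this tends to $0$ as $t\to\infty$. We integrate \eqref{main} over $[0,\infty)$. For a bounded periodic function $P$ with mean $\bar P$, one has $\int_0^\infty e^{-\epsilon t}P\,dt=\bar P/\epsilon+O(1)$. Therefore
$$\lim_{\ga\uparrow\ga_*}(\ga_*-\ga)\,\Omega_\ga(0)=-\sum_{\ga_{ij}=\ga_*}\frac{C_{ij}(\ga_*)}{\Lambda_i'(\ga_*)}\,\mathcal R(c_i,c_j).$$
By Proposition~\ref{pr:sign}, all terms of this sum are nonzero and have the same sign. Thus $|\Omega_\ga(0)|\to\infty$ as $\ga\uparrow\ga_*$. On the other hand,
$$|\Omega_\ga(0)|\le C\sum_ne^{\ga n}|v_n(0)|\le C\big(\|v(0)\|+\|e^{\bar\ga n}v(0)\|\big),$$
uniformly for $\ga\in[\frac12\ga_*,\ga_*)$. This contradiction proves Proposition~\ref{pr:tail}. \qed

\appendix
\section{Proof of Proposition~\ref{pr:lin}}\label{app}

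Averaging the conserved energy in time gives $H(U_c)=\int(\frac12\pi_c^2+V(\phi_c))\,dx$. By \eqref{prof} and \eqref{e1},
$$\frac{d}{dc}H(U_c)=\ka^{2\nu-3}\Big(6(\nu-\tfrac12)\int\vp_0^2+o(1)\Big)>0 .$$

We follow the Floquet approach of \cite{FP3}. Let $\mathcal M$ be the flow over a time $1/c$ composed with the shift by one site, acting on the space with norm $\|e^{\ka n/2}\cdot\|$. By Duhamel's formula, it is a compact perturbation of the corresponding free operator. By \eqref{free}, the latter has spectral radius at most $e^{\om(\ka/2)/c-\ka/2}<1$. So the spectrum of $\mathcal M$ outside a disc of radius less than $1$ consists of finitely many eigenvalues of finite multiplicity.

Write an eigenvalue of modulus at least $1$ as $e^{\la/c}$, with $\re\la\ge0$ and $|\im\la|\le\pi c$. The corresponding solution has first component $e^{\la t}Y(n-ct)$, where $e^{\ka x/2}Y\in H^1$ and $Y$ solves \eqref{eig}. The function $Y$ determines the eigenvector, so $Y\neq0$. After rescaling,
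\begin{equation}\label{BS}
Y=M_{\ka,\ell}(\partial_\xi)(q_\ka Y)\qquad\text{in }L^2(e^{\xi}d\xi).
\end{equation}

We first exclude large $\ell$. On the line $\re z=-\ka/2$, write
$$M_{\ka,\ell}=\frac{\ka^2\om}2\Big(\frac1{cz-\la-\om}-\frac1{cz-\la+\om}\Big),\qquad d=\operatorname{dist}(\im z,2\pi\mathbb Z).$$
Both denominators have real part at most $-\delta\ka(\ka+d)^2$, and $|\om|\le C(\ka+d)$. Hence $|M_{\ka,\ell}|\le C/A$ when $d\ge A\ka$. Now let $d\le A\ka$.
\begin{itemize}
\item If $\im z$ is near a nonzero multiple of $2\pi$, both denominators have modulus at least $1$.
\item If $\im z$ is near $0$, the first has modulus at least $\ka^3(|\ell|/24-C_A)$, and the second at least $\ka/2$.
\end{itemize}
Choose $A$ large, then $\ell_1$ large, then $\ka$ small. We get $\sup|M_{\ka,\ell}|\,\|q_\ka\|_\infty<1$ for $|\ell|\ge\ell_1$, and \eqref{BS} has no nonzero solution.

For $|\ell|<\ell_1$, Lemma~\ref{le:K}(i) shows that $\la=0$ and that $Y$ is a multiple of $\phi_c'$. Thus $1$ is the only eigenvalue of modulus at least $1$, and it is geometrically simple. Since $\partial_cU_c-t\,\partial_xU_c$ solves the linearized equation, $(\mathcal M-1)\partial_cU_c=-c^{-1}\partial_xU_c$.

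The functional $v\mapsto\langle H'(U_c),v\rangle$ is conserved by the linearized flow, so it vanishes on the range of $\mathcal M-1$. It vanishes on $\partial_xU_c$ and equals $dH(U_c)/dc\ne0$ on $\partial_cU_c$. The Jordan chain therefore has length exactly two. Let $P(t)$ be the Riesz projection at $1$ of the operator $\mathcal M$ based at time $t$. On its kernel the spectral radius is less than $1$, and on its range the flow grows at most linearly. This gives both estimates. \qed

\end{document}
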